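\documentclass[a4paper]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate]{label=\textup{(\roman*)}}
\newtheorem{THM}{Theorem}[section]
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{COR}[THM]{Corollary}
\theoremstyle{definition}
\newtheorem{EX}[THM]{Example}
\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\smallsetminus}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\ball}{ball}

\title{Trees of tangles in coarse graph theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We prove the canonical tree-of-tangles theorem, and the duality between tangles and branch-width, for separations measured by the number of balls needed to cover their separator. These separations are not even structurally submodular, yet both theorems hold with the exact number of balls: only the radius grows, by a factor independent of the graph. We also decompose every graph into coarsely unbreakable parts, with linear bounds. This proves the conjecture of Abrishami et al.\ on coarse balanced separators.
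\end{abstract}

\section{Introduction}

A tangle locates a highly connected region of a graph by choosing a side of every separation of low order. Robertson and Seymour~\cite{GMX} proved two theorems about tangles on which the subject still rests. The first describes how the tangles of a graph are arranged. We state it in its later, canonical form, in which the automorphisms of the graph act on the decomposition.

\begin{THM}[\cite{GMX,CDHS,DHL}]\label{thm:classical-tot}
Every graph has a canonical tree-decomposition which distinguishes any two distinguishable tangles by a separation of the least possible order.
\end{THM}

The second describes the graphs in which there is no tangle to be found.

\begin{THM}[\cite{GMX}]\label{thm:classical-dual}
For $k\ge3$, a graph has no tangle of order $k$ if and only if its branch-width is less than~$k$.
\end{THM}

Much subsequent work has asked how little these theorems need to assume about the order of a separation. They have been extended to abstract separation systems with submodular order functions~\cite{DHL,DO,vBD}. Diestel, Erde and Wei\ss auer~\cite{DEW} required only \emph{structural submodularity}: of any two separations in the system, the join or the meet is in the system again. Elbracht, Kneip and Teegen~\cite{EKT} reduced the tree-of-tangles theorem to their Splinter Lemma, which asks only that a suitable corner of two crossing separations is available. In each case one uncrosses separations again and again, relying on the fact that this never leads out of the system.

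Coarse graph theory~\cite{GP}, which studies graphs up to quasi-isometry, offers no such guarantee. Here a ball of bounded radius takes the place of a vertex. Call a vertex set \emph{$(k,r)$-coverable} if it lies in the union of at most $k$ balls of radius~$r$, and call a separation a \emph{$(k,r)$-separation} if its separator is $(k,r)$-coverable. A \emph{tangle of order $k$ at scale~$r$} orients the $(k-1,r)$-separations, subject to the usual tangle axiom. At scale~$0$ these are the ordinary tangles.

Two coarse separations can be uncrossed, but only at the cost of a larger radius. Since the number of uncrossings needed for a tree of tangles grows with the graph, the known proofs give no bound on the radius. The systems of $(k,r)$-separations are in general not structurally submodular, and need not contain any tree of tangles (Example~\ref{ex}). Nor do classical theorems always have a coarse version: the proposed coarse forms of Menger's theorem and of the grid theorem are false~\cite{NSSMenger,AD}.

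We show that both tangle theorems do have coarse versions, and that these lose nothing in the number of balls.

\begin{THM}\label{thm:tot}
Let $k\ge1$, $r\ge0$ and $R=(4k)^{6k}r$. Every graph has a canonical tree-decomposition with $(k-1,R)$-coverable adhesion sets such that, for every $\ell<k$, any two tangles of order greater than $\ell$ at scale $R$ that are distinguished by an $(\ell,r)$-separation are distinguished by an $(\ell,R)$-separation of the decomposition.
\end{THM}

For $r=0$ and large $k$ this is Theorem~\ref{thm:classical-tot}.

\begin{THM}\label{thm:dual}
For every $k\ge2$ there is a constant $c_k$ such that the following holds for all graphs $G$ and all $r\ge1$.
\begin{enumerate}
\item If $G$ has a branch-decomposition with $(k-1,r)$-coverable middle sets, then $G$ has no tangle of order $k$ at scale~$r$.
\item If $G$ has no tangle of order $k$ at scale $r$, then $G$ has a branch-decomposition with $(k-1,c_kr)$-coverable middle sets.
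\end{enumerate}
\end{THM}

Both theorems come from one lemma, the Corner Lemma of Section~\ref{sec:corner}. It gives conditions under which a separation can be uncrossed with arbitrarily many others while its radius is increased only once. In Section~\ref{sec:corner-appl} we construct the two decompositions in such a way that every separation in them arises from $O(k)$ successive applications of this lemma.

If we give up a constant factor in the number of balls, we can make the radius linear in $k$ and also control the parts of the decomposition.

\begin{THM}\label{thm:unbreakable}
Let $k\ge1$ and $r\ge0$. Every graph has a tree-decomposition $(T,(V_t)_{t\in T})$ with $(10k,48kr)$-coverable adhesion sets such that, for every $t\in T$ and every $(k,r)$-separation $(A,B)$, one of $V_t\cap A$ and $V_t\cap B$ is $(10k,48kr)$-coverable.
\end{THM}

This is a coarse version of the decomposition into unbreakable parts due to Cygan, Lokshtanov, Pilipczuk, Pilipczuk and Saurabh~\cite{CLPPS}; see also~\cite{lean}.

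A set $X$ is a \emph{balanced separator} for a non-negative weighting of $V(G)$ if every component of $G-X$ has at most half the total weight. Abrishami, Czy\.zewska, Kluk, Pilipczuk, Pilipczuk and Rz\k{a}\.zewski~\cite{ACKPPR} conjectured that a graph with a $(k,r)$-coverable balanced separator for every weighting has a tree-decomposition into $(k',r')$-coverable parts, where $k'$ and $r'$ depend only on $k$ and~$r$. For graphs on $n$ vertices they obtained $O(k\log n)$ balls of radius~$r$, or $O(k^2\log k)$ balls of radius $r(\log k+\log\log n+O(1))$. They also settled the case of bounded doubling dimension, and further special cases appear in~\cite{CH}. We know of no earlier proof for all graphs. Theorem~\ref{thm:unbreakable} gives one, with linear bounds:

\begin{COR}\label{cor:balanced}
Let $k\ge1$. If every weighting of $V(G)$ has a $(k,r)$-coverable balanced separator, then $G$ has a tree-decomposition into $(30k,96kr)$-coverable parts.
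\end{COR}

Theorem~\ref{thm:unbreakable} rests on a second lemma, the Covering Lemma of Section~\ref{sec:cover}. In Section~\ref{sec:cover-appl} we deduce the theorem and its corollary, and conclude that coarse tangles are the only obstruction to being quasi-isometric to a graph of bounded tree-width.

All graphs in this paper are finite.

\section{Coarse separations and tangles}\label{sec:terms}

Let $G=(V,E)$ be a graph with distance function~$d$. For real $\rho$ we write $\ball(v,\rho)=\{u\in V: d(u,v)\le\rho\}$. Non-empty balls induce connected subgraphs. Only the empty set is $(0,\rho)$-coverable, and no set is $(-1,\rho)$-coverable.

A \emph{separation} is a pair $(A,B)$ of vertex sets with $G[A]\cup G[B]=G$, and $A\cap B$ is its \emph{separator}. A \emph{tangle of order $k$ at scale~$\rho$} is a set $\tau$ of $(k-1,\rho)$-separations that contains $(A,B)$ or $(B,A)$ for each of them and satisfies
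\[
G[A_1]\cup G[A_2]\cup G[A_3]\ne G\quad\text{for all }(A_1,B_1),(A_2,B_2),(A_3,B_3)\in\tau. \tag{T}\label{T}
\]
Here and in similar conditions, repetitions are allowed. A separation \emph{distinguishes} two tangles if they contain opposite orientations of it. The edges of a tree-decomposition induce separations in the usual way, whose separators are the \emph{adhesion sets}. A \emph{branch-decomposition} of $G$ is a tree of maximum degree at most~$3$ with the edges of $G$ placed at distinct leaves. The \emph{middle set} of an edge of this tree consists of the vertices of $G$ incident with edges placed on both of its sides.

For uncrossing it is easier to work with subsets of $\Omega=V\cup E$. We write $X^c=\Omega\sm X$, and say that $X$ \emph{splits} a set if both $X$ and $X^c$ meet it. Let $\Omega(v)$ consist of the vertex $v$ and the edges at~$v$, and put $V(X)=\{v:\Omega(v)\cap X\ne\emptyset\}$. Then $(V(X),V(X^c))$ is a separation with separator
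\[
\partial X=\{v\in V: X\text{ splits }\Omega(v)\}.
\]
We call $X$ an \emph{$(\ell,\rho)$-set} if $\partial X$ is $(\ell,\rho)$-coverable. If $Y$ is a Boolean combination of $X_1,\dots,X_n$, then $\partial Y\sub\bigcup_i\partial X_i$. Two sets $X,Y$ are \emph{nested} if one of their four \emph{corners} $X\cap Y$, $X\cap Y^c$, $X^c\cap Y$, $X^c\cap Y^c$ is empty.

Let $\tau$ be a tangle of order $k$ at scale~$\rho$. A set $X$ is \emph{$\tau$-small} if $(V(X),V(X^c))\in\tau$, and $\tau$ \emph{lives in} $X$ if $X^c$ is $\tau$-small. By~\eqref{T} no three $\tau$-small sets cover~$\Omega$. Hence exactly one of any two complementary $(k-1,\rho)$-sets is $\tau$-small, and
\[
\text{a $(k-1,\rho)$-set contained in the union of two $\tau$-small sets is $\tau$-small.}\tag{S}\label{S}
\]
A set \emph{distinguishes} two tangles if its separation does. An \emph{$(\ell,\rho)$-orientation} is a family of $(\ell,\rho)$-sets that contains at least one set from each complementary pair of them.

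\begin{LEM}\label{lem:translate}\leavevmode
\begin{enumerate}
\item If two tangles of order greater than $\ell$ at scale $R\ge r$ are distinguished by an $(\ell,r)$-separation, then they are distinguished by an $(\ell,r)$-set.
\item Let $k\ge2$ and $r\ge1$. If some $(k-1,r)$-orientation $O$ contains all singletons and has no three members covering $\Omega$, then $G$ has a tangle of order $k$ at scale~$r$.
\end{enumerate}
\end{LEM}

\begin{proof}
For $A\sub V$ let $X_A=A\cup E(G[A])$. If $(A,B)$ is a separation then $X_B^c\sub X_A$, and every $Y$ with $X_B^c\sub Y\sub X_A$ satisfies $\partial Y\sub A\cap B$.

(i) Let $(A,B)\in\tau$ and $(B,A)\in\tau'$. Then $X_A^c$ is not $\tau$-small, since $G[A]\cup G[V(X_A^c)]=G$. Also $X_A$ is not $\tau'$-small, since $V(X_A)=A$. So $X_A$ distinguishes $\tau$ and~$\tau'$.

(ii) Let $\tau$ consist of the $(k-1,r)$-separations $(A,B)$ with $X_A\in O$. It satisfies~\eqref{T}. If $(A,B)$ is a $(k-1,r)$-separation with $(B,A)\notin\tau$, then $X_B^c\in O$. Add the missing elements of $X_A$ to this set one at a time. Every set obtained lies in $O$, since its complement, the previous set and a singleton cover~$\Omega$. Thus $(A,B)\in\tau$.
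\end{proof}

Some increase of the radius in Theorem~\ref{thm:tot} is unavoidable.

\begin{EX}\label{ex}
Let $R\ge r\ge1$ and $L>10R$ be integers. Take four disjoint cycles $Q_i$ of length $2L$, indexed modulo~$4$, with antipodal vertices $a_i,b_i\in Q_i$. Join $b_i$ to $a_{i+1}$ by a path $P_i$ of length $2L$ with midpoint~$m_i$. Add two vertices $x,y$, and join each of the pairs $xm_1$, $xm_3$, $ym_2$, $ym_4$, $xy$ by a new path of length~$r$.

A ball of radius at most $R$ meets $Q_i$ in a path of at most $2R+1$ vertices, if at all. So orienting the $(1,R)$-separations towards the majority of $Q_i$ gives a tangle $\tau_i$ of order $2$ at scale~$R$. A $(1,r)$-separation can distinguish $\tau_i$ from $\tau_{i+1}$ only if its ball meets~$P_i$. As $P_i$ and $P_{i+1}$ have distance $3r$, it can therefore divide the four tangles only as $\tau_1\tau_2\,|\,\tau_3\tau_4$ or as $\tau_2\tau_3\,|\,\tau_4\tau_1$. The balls around $y$ and $x$ realise these two divisions. Both are needed to distinguish all four tangles, and any two separations realising them cross.

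Thus no nested set of $(1,r)$-separations distinguishes the~$\tau_i$. By~\cite{DEW,EKT}, these separations are not structurally submodular, and the sets of distinguishers do not splinter.
\end{EX}

\section{The Corner Lemma}\label{sec:corner}

A function $f$ on the subsets of a set is \emph{symmetric} if $f(X)=f(X^c)$, and \emph{submodular} if $f(X\cap Y)+f(X\cup Y)\le f(X)+f(Y)$. Together these imply $f(X\sm Y)+f(Y\sm X)\le f(X)+f(Y)$. As long as only boundedly many balls are involved, coarse order can be modelled by such a function.

\begin{LEM}\label{lem:cluster}
Let $X_1,\dots,X_n\sub\Omega$ be such that $\bigcup_i\partial X_i$ is $(m,\rho)$-coverable. Then there is a symmetric submodular function $f\colon2^\Omega\to\mathbb N$ such that every Boolean combination $Y$ of the $X_i$ is an $(f(Y),4m\rho)$-set, and satisfies $f(Y)\le j$ if it is a $(j,\rho)$-set.
\end{LEM}

\begin{proof}
Cover $W=\bigcup_i\partial X_i$ by at most $m$ balls of radius $\rho$, and double their radii. A \emph{cluster} is the union of the balls in one component of the intersection graph of these larger balls. The clusters are disjoint and connected, and each lies in a ball of radius~$4m\rho$.

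Let $f(Y)$ be the number of clusters that meet~$\partial Y$. A cluster $C$, being connected, meets $\partial Y$ if and only if $Y$ splits $\bigcup_{v\in C}\Omega(v)$. The indicator function of splitting a fixed set is symmetric and submodular, and hence so is~$f$.

If $Y$ is a Boolean combination of the $X_i$ then $\partial Y\sub W$, so $f(Y)$ clusters cover~$\partial Y$. Moreover, if $\ball(z,\rho)$ contains a vertex $w\in W$, then $z$ lies in the cluster of~$w$. So $j$ balls of radius $\rho$ meet $W$ in at most $j$ clusters.
\end{proof}

To pass to arbitrarily many sets we use that coverability can be tested on few vertices:
\[
\parbox{0.8\textwidth}{if every set of at most $j+1$ vertices of $W$ is $(j,\rho)$-coverable, then $W$ is $(j,2\rho)$-coverable.}\tag{H}\label{H}
\]
Indeed, a maximal subset of $W$ with pairwise distances greater than $2\rho$ then has at most $j$ elements.

Given $k$, we write $\lambda=16k^2$ from now on. Consider a set $X\sub\Omega$ and a sequence of $n$ operations, the $i$-th of which either \emph{adds} or \emph{removes} a given set $D_i\sub\Omega$. For $J\sub\{1,\dots,n\}$ let $X_J$ be obtained from $X$ by performing the operations in $J$ in increasing order. The \emph{opposite corners} of the $i$-th operation are the sets
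\[
D_i\cap X_J\ \text{ if it adds }D_i,\qquad D_i\sm X_J\ \text{ if it removes }D_i,
\]
where $J$ ranges over the subsets of $\{1,\dots,i-1\}$.

\begin{LEM}[Corner Lemma]\label{lem:corner}
Let $X$ be a $(j,\rho)$-set and each $D_i$ an $(\ell_i,\rho)$-set, where $j,\ell_i<k$. Suppose that, for each $i$, no opposite corner of the $i$-th operation is an $(\ell_i-1,\lambda\rho)$-set. Then every $X_J$ is a $(j,\lambda\rho)$-set.

Moreover, let $\tau$ be a tangle of order greater than $j$ at scale at least $\lambda\rho$ for which all the $D_i$ are small. Then $\tau$ lives in $X_J$ if and only if it lives in~$X$.
\end{LEM}

\begin{proof}
Let $U$ be a set of at most $j+1$ vertices of~$\partial X_J$. For each $v\in U$ choose two elements of $\Omega(v)$, one in $X_J$ and one outside it. For each chosen element $e$ take the last $i\in J$ with $e\in D_i$, if there is one. Let $I$ be the set of these at most $2k$ indices. Whether $e$ belongs to the resulting set is decided by the last operation that involves it, so $X_I$ and $X_J$ agree on the chosen elements. Hence $U\sub\partial X_I$.

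Apply Lemma~\ref{lem:cluster} to $X$ and the $D_i$ with $i\in I$, taking $m=2k^2\ge(2k+1)(k-1)$. Perform the operations in $I$ one after another. When the $i$-th operation turns $Y$ into $Y'$, its opposite corner $Q$ at $Y$ satisfies $f(Q)\ge\ell_i\ge f(D_i)$ by assumption. Since $f(Y')+f(Q)\le f(Y)+f(D_i)$, we get $f(Y')\le f(Y)$. Therefore $f(X_I)\le f(X)\le j$, and $U$ is $(j,8k^2\rho)$-coverable. The first assertion now follows from~\eqref{H}.

On the way from $X$ to $X_J$ all sets are $(j,\lambda\rho)$-sets, and consecutive ones differ only inside some~$D_i$. By~\eqref{S}, one of them is $\tau$-small if and only if the next one is.
\end{proof}

\section{Applications of the Corner Lemma}\label{sec:corner-appl}

In both applications we treat one value of $\ell$ at a time, and allow separations with fewer balls a larger radius. The radius produced at one stage is then small compared with the scale at which the next stage excludes separations with fewer balls.

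\subsection{A canonical tree of coarse tangles}

Fix $k$, $r$ and $R$ as in Theorem~\ref{thm:tot}. Put $\rho_\ell=\lambda^{3(k-1-\ell)}r$ for $-1\le\ell\le k-1$, so that $\rho_{k-1}=r$ and $\rho_{-1}=R$. A tangle of order greater than $k$ restricts to one of order $k$, so in this subsection all tangles have order at most $k$ and scale~$R$. A construction is \emph{canonical} if it commutes with the automorphisms of~$G$.

Call a set $\cC$ of tangles \emph{$\ell$-coherent} if they all have order greater than $\ell$ and no $(\ell-1,\rho_{\ell-1})$-set distinguishes two of them. Given such a set $\cC\ne\emptyset$, write $\rho=\rho_\ell$, so that $\rho_{\ell-1}=\lambda^3\rho$. Two tangles in $\cC$ are \emph{equivalent} if no $(\ell,\rho)$-set distinguishes them. A subset of $\Omega$ is \emph{negligible} if it lies in an $(\ell-1,\lambda^3\rho)$-set that is small for one, and hence for all, of the tangles in~$\cC$.

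If $\tau\in\cC$, then by~\eqref{S} every $(\ell-1,\lambda^3\rho)$-set inside a $\tau$-small set is negligible. So when we apply the Corner Lemma with $\tau$-small sets $D_i$, with $\ell_i=\ell$ and with radius at most $\lambda^2\rho$, it suffices to check that no opposite corner is negligible.

We first separate the equivalence classes from each other. Taking an infimum of separations for each tangle is also the starting point of the canonical construction of Elbracht and Kneip~\cite{EK}.

\begin{LEM}\label{lem:stars}
Let $\cC$ be $\ell$-coherent. One can canonically assign to every $\tau\in\cC$ a family $\cD_\tau$, depending only on its equivalence class, such that:
\begin{enumerate}
\item $\cD_\tau$ consists of pairwise disjoint $\tau$-small $(\ell,\lambda^2\rho)$-sets, in each of which some tangle of $\cC$ lives;
\item if $\tau,\pi\in\cC$ are inequivalent, there are $D\in\cD_\tau$ and $D'\in\cD_\pi$ with $D\cup D'=\Omega$.
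\end{enumerate}
\end{LEM}

\begin{proof}
Call an $(\ell,\rho)$-set \emph{light} if at most half the tangles of $\cC$ live in it. Let $\cL_\tau$ be the family of light sets in which $\tau$ lives, and write $\pi\preceq\tau$ if $\cL_\pi\supseteq\cL_\tau$. Of any two complementary $(\ell,\rho)$-sets one is light, so $\pi$ and $\tau$ are equivalent if and only if $\cL_\pi=\cL_\tau$.

Let $A_\tau=\bigcap\cL_\tau$, with $A_\tau=\Omega$ if $\cL_\tau$ is empty. We claim that $A_\tau$ is an $(\ell,\lambda\rho)$-set in which $\tau$ lives. This is clear if $\cL_\tau$ is empty. Otherwise start from some $X\in\cL_\tau$ and remove the $\tau$-small sets $Y^c$ with $Y\in\cL_\tau$. The opposite corners for $Y^c$ contain $X^c\cap Y^c$. Since $X$ and $Y$ are light and $\tau$ lives in both, some $\pi\in\cC$ lives in neither. If $X^c\cap Y^c$ were negligible, three $\pi$-small sets would cover~$\Omega$. So the Corner Lemma proves the claim. Note that $\pi\preceq\tau$ implies $A_\pi\sub A_\tau$, while $\pi\not\preceq\tau$ implies by~\eqref{S} that $A_\tau$ is $\pi$-small.

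Next put
\[
C_\tau=A_\tau\sm\bigcup\{A_\pi:\pi\in\cC\text{ is incomparable with }\tau\}.
\]
Each set $A_\pi$ removed here is $\tau$-small, and its opposite corners contain $A_\pi\sm A_\tau$. This set is not negligible, because $A_\pi^c$ and $A_\tau$ are $\pi$-small. By the Corner Lemma, $C_\tau$ is an $(\ell,\lambda^2\rho)$-set in which $\tau$ lives. It is $\pi$-small whenever $\pi\not\preceq\tau$. In particular the sets $C_\tau$ are non-empty, and they differ for inequivalent tangles.

Any two sets $C_\pi,C_\tau$ are disjoint or comparable by inclusion. If $\pi$ and $\tau$ are incomparable, they are disjoint by definition. So let $\pi\preceq\tau$. If some $\varphi$ incomparable with $\tau$ satisfies $\pi\preceq\varphi$, then $C_\pi\sub A_\varphi$ avoids~$C_\tau$. Otherwise every $\varphi$ incomparable with $\tau$ is also incomparable with $\pi$, and hence $C_\pi\sub C_\tau$.

Let $\cD_\tau$ consist of the maximal sets of the form $C_\pi\subsetneq C_\tau$, together with $C_\tau^c$ if this is non-empty. These sets are pairwise disjoint. Suppose that $C_\pi\subsetneq C_\tau$. Then $\pi$ lives in $C_\tau$, so $\pi\preceq\tau$. As the two are inequivalent we have $\tau\not\preceq\pi$, so $C_\pi$ is $\tau$-small. The set $C_\tau^c$ is $\tau$-small too. If it is non-empty, then $\cL_\tau\ne\emptyset$, so $C_\tau$ lies in a light set and some tangle of $\cC$ lives in~$C_\tau^c$. This proves~(i).

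For (ii), take $D=C_\tau^c$ and $D'=C_\pi^c$ if $C_\tau$ and $C_\pi$ are disjoint. Otherwise we may assume that $C_\pi\subsetneq C_\tau$, and we take $D\in\cD_\tau$ containing $C_\pi$ and $D'=C_\pi^c$.
\end{proof}

We now insert the separations with more balls into these stars.

\begin{LEM}\label{lem:levels}
Let $0\le\ell\le k$. One can canonically assign to every $\ell$-coherent set $\cC$ a family $N_\ell(\cC)$ of pairwise nested sets, closed under complements, such that:
\begin{enumerate}
\item every member is, for some $j$, a $(j,\rho_{\ell-1})$-set distinguishing two tangles in $\cC$ of order greater than~$j$;
\item any two tangles in $\cC$ of order greater than $j$ that are distinguished by a $(j,r)$-set are distinguished by a $(j,\rho_{\ell-1})$-set in~$N_\ell(\cC)$.
\end{enumerate}
\end{LEM}

\begin{proof}
We use downward induction on~$\ell$. If $\cC$ is empty, as it must be for $\ell=k$, take the empty family. Otherwise, for $\tau\in\cC$ let $\cC_\tau$ consist of the tangles equivalent to $\tau$ whose order is greater than $\ell+1$. This set is $(\ell+1)$-coherent. Let $M_\tau$ consist of the members of $N_{\ell+1}(\cC_\tau)$ of size at most $|\Omega|/2$. Any two of these are disjoint or comparable: they are nested, and if they cover $\Omega$ then they are disjoint.

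For $X\in M_\tau$ form $X^*$ by adding each $D\in\cD_\tau$ for which $D\sm X$ is negligible, and removing every other $D\in\cD_\tau$. No $D\in\cD_\tau$ is a union of two negligible sets, since some tangle of $\cC$ lives in it. As the members of $\cD_\tau$ are disjoint, the opposite corner is $D\cap X$ for an added set $D$ and $D\sm X$ for a removed one. In neither case is it negligible. So if $X$ is a $(j,\rho)$-set with $j<k$, the Corner Lemma shows that
\begin{equation}\label{eq:shift}
\parbox{0.8\textwidth}{$X^*$ is a $(j,\lambda^3\rho)$-set, and a tangle in $\cC_\tau$ of order greater than $j$ lives in $X^*$ if and only if it lives in~$X$.}
\end{equation}
Let $N_\ell(\cC)$ consist of the sets in $\cD_\tau\cup\{X^*:X\in M_\tau\}$ for all $\tau\in\cC$, and their complements. This definition involves no choices.

To check nestedness, let first $X,Y\in M_\tau$. If $X\sub Y$ then $X^*\sub Y^*$. If $X$ and $Y$ are disjoint then so are $X^*$ and $Y^*$, since $D\sm X$ and $D\sm Y$ cannot both be negligible. A set constructed for $\tau$ splits no member of $\cD_\tau$, and so it is nested with all of them. For inequivalent $\tau$ and $\pi$, take $D$ and $D'$ from Lemma~\ref{lem:stars}(ii). Up to taking complements, the sets constructed for $\tau$ lie in $D^c$ and those constructed for $\pi$ lie in $(D')^c$. These two sets are disjoint, so the whole family is nested.

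Assertion (i) follows from Lemma~\ref{lem:stars}(i), the induction hypothesis and~\eqref{eq:shift}. For (ii), let $\tau$ and $\pi$ be the two tangles. Then $j\ge\ell$ by coherence. If they are inequivalent, the set $D$ from Lemma~\ref{lem:stars}(ii) distinguishes them, as $D^c\sub D'$ is $\pi$-small. If they are equivalent then $j>\ell$, so both lie in $\cC_\tau$, and we use the induction hypothesis and~\eqref{eq:shift}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tot}]
The set $\cC$ of all tangles is $0$-coherent. The family $N_0(\cC)$ is therefore invariant under the automorphisms of $G$, and it consists of $(k-1,R)$-sets other than $\emptyset$ and~$\Omega$. Like every finite nested family of proper bipartitions, it is represented by a unique tree $T$ with a map $\Omega\to V(T)$, in such a way that the edges of $T$ correspond bijectively to these bipartitions. The automorphisms of $G$ act on~$T$.

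Put $v\in V_t$ if $t$ lies in the smallest subtree containing the image of~$\Omega(v)$. This defines a tree-decomposition whose separations are the $(V(X),V(X^c))$ with $X\in N_0(\cC)$. It distinguishes tangles as required, by Lemmas~\ref{lem:translate}(i) and~\ref{lem:levels}(ii).
\end{proof}

\subsection{Duality for coarse tangles}

Fix $k\ge2$ and $r\ge1$, so that every singleton is a $(k-1,r)$-set. Given a radius $\rho$ and a family $O$ of subsets of $\Omega$, we define the \emph{$(\rho,O)$-branched} sets recursively. A $(k-1,\rho)$-set is branched if it has at most one element, or lies in a member of $O$, or is the disjoint union of two branched sets.

A \emph{layout} is a tree with at least one edge and maximum degree at most~$3$, together with a map from $\Omega$ to its leaves. The preimages of the leaves are its \emph{leaf sets}, which may be empty. Every edge \emph{displays} two complementary subsets of~$\Omega$. Thus $\Omega$ is $(\rho,O)$-branched if and only if some layout displays only $(k-1,\rho)$-sets, and each of its leaf sets with at least two elements lies in a member of~$O$.

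We shall apply the classical duality theorem to ground sets of bounded size, in the following form.

\begin{THM}[{\cite[Section~3]{GMX}}]\label{thm:RS}
Let $f$ be an integer-valued symmetric submodular function on the subsets of a finite set $\Pi$ with $|\Pi|\ge2$, and suppose that $f<k$ on singletons. Then one of the following exists:
\begin{enumerate}
\item a tree of maximum degree at most $3$ with leaf set $\Pi$ that displays only sets with $f<k$;
\item a family $\cT$ of sets with $f<k$ that contains one from each complementary pair of such sets, contains all singletons, and has no three members covering~$\Pi$.
\end{enumerate}
\end{THM}

The next proof refines a partition until no part is a union of three sets of lower order. This is the coarse form of the technique of titanic partitions~\cite{GMX,HO}.

\begin{LEM}\label{lem:bounded}
There is a constant $g\ge1$, depending only on $k$, with the following property. If $G$ has no tangle of order $k$ at scale $r$, and $O$ is a family of at most six $(k-1,\rho)$-sets covering $\Omega$, where $\rho\ge r$, then $\Omega$ is $(g\rho,O)$-branched.
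\end{LEM}

\begin{proof}
For $j<k$, any six or fewer $(j,\sigma)$-sets can be shrunk to pairwise disjoint $(j,24k\sigma)$-sets with the same union. Indeed, take $f$ from Lemma~\ref{lem:cluster}. Whenever two of the current sets $Y,Y'$ meet, we can replace $Y$ by $Y\sm Y'$, or $Y'$ by $Y'\sm Y$, without increasing its $f$-value.

Shrink $O$ in this way to a partition $\Pi$ of $\Omega$, give every part the label $k-1$, and put $\sigma=24k\rho$. While some part with label $j$ is a union of three $(j-1,\lambda\sigma)$-sets, shrink these to disjoint sets, replace the part by the non-empty ones among them, label these $j-1$, and multiply $\sigma$ by $24k\lambda$. Labels never become negative, so this process stops after at most $6\cdot3^k$ steps, with at most $6\cdot3^k$ parts. A part $Y$ with label $j$ is then a $(j,\sigma)$-set. Call a subset of $Y$ \emph{large} if it is not a $(j-1,\lambda\sigma)$-set. Of any three sets with union $Y$, one is large.

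If $|\Pi|\le1$ there is nothing to prove. Otherwise apply Lemma~\ref{lem:cluster} to the parts, with radius $\lambda\sigma$ and $m=6k\cdot3^k$, and apply Theorem~\ref{thm:RS} to the resulting function $f$ on unions of parts. In outcome~(i), $\Omega$ is $(4m\lambda\sigma,O)$-branched. Since $\sigma/\rho$ is bounded in terms of $k$, this is what we want. It remains to exclude a family $\cT$ as in~(ii).

Given a $(k-1,r)$-set $X$, call a union $Z$ of parts an \emph{approximation} of $X$ if $Y\cap X$ is large for all parts $Y\sub Z$, and $Y\sm X$ is large for all other parts~$Y$. Approximations exist, and their complements approximate~$X^c$. Each arises from $X$ by adding some parts and removing the others, with large opposite corners. By the Corner Lemma it is a $(k-1,\lambda\sigma)$-set, so its $f$-value is less than~$k$. One can pass between any two approximations of $X$ through approximations that differ in one part at a time. Hence either all of them lie in $\cT$ or none does.

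The sets $X$ whose approximations lie in $\cT$ thus form a $(k-1,r)$-orientation. It contains every singleton, because every part is large in itself, so that a singleton has an approximation with at most one part. If three sets cover $\Omega$, then every part meets one of them in a large set, so their largest approximations cover $\Omega$ too. Therefore no three members of this orientation cover~$\Omega$. Now Lemma~\ref{lem:translate}(ii) yields a tangle of order $k$ at scale $r$, a contradiction.
\end{proof}

The main step deals with orientations to which Lemma~\ref{lem:bounded} does not apply.

\begin{LEM}\label{lem:descent}
Let $0\le\ell<k$ and $\rho\le\sigma$. Suppose that $\Omega$ is $(\sigma,O)$-branched for every $(\ell,\rho)$-orientation~$O$. Then $\Omega$ is $(\lambda^3\sigma,P)$-branched for every $(\ell-1,\lambda^3\sigma)$-orientation $P$ in which no six members cover~$\Omega$.
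\end{LEM}

\begin{proof}
In this proof \emph{branched} means $(\lambda^3\sigma,P)$-branched. A set is \emph{negligible} if it lies in a member of $P$, and \emph{meagre} if it is a union of three negligible sets. If neither $Q$ nor $Q^c$ is negligible, then $Q$ is not an $(\ell-1,\lambda^3\sigma)$-set. This is how we shall verify the premise of the Corner Lemma.

\medskip\noindent
\emph{Claim 1. Let $O$ be an $(\ell,\rho)$-orientation in which no member has a negligible complement. Then there is a layout displaying only $(k-1,\lambda\sigma)$-sets in which every leaf set has at most one element, or is negligible, or is an $(\ell,\lambda\sigma)$-set contained in a member of~$O$.}

\smallskip
Take a layout showing that $\Omega$ is $(\sigma,O)$-branched, and visit each leaf once. If its current leaf set has at least two elements and is not negligible, choose a member of $O$ containing this set, and move all the elements of that member to the leaf. Such a member exists, because a leaf set can only shrink before its leaf is visited.

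Let the $i$-th move enlarge the leaf set $L_i$ to $D_i\in O$. Then $L_i$ is part of the original set at that leaf, and it avoids $D_1,\dots,D_{i-1}$. For the set displayed on a fixed side of a fixed edge, the $i$-th move adds $D_i$ if the leaf is on this side, and removes $D_i$ otherwise. In both cases all its opposite corners $Q$ satisfy $L_i\sub Q\sub D_i$, so neither $Q$ nor $Q^c$ is negligible. By the Corner Lemma the final layout displays only $(k-1,\lambda\sigma)$-sets.

The leaf of the $h$-th move ends up with the set $D_h\sm\bigcup_{i>h}D_i$. The opposite corners for removing $D_i$ again lie between $L_i$ and $D_i$, so this is an $(\ell,\lambda\sigma)$-set. All other leaf sets were negligible or of size at most one when visited, and they remain so. This proves Claim~1.

\medskip\noindent
\emph{Claim 2. If $X$ is an $(\ell,\lambda\sigma)$-set and $X^c$ is not meagre, then $X$ is branched.}

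\smallskip
We may assume that $X$ is not negligible. Call a set $A$ \emph{admissible} if $X^c\sm A$ is not negligible. The set $X$ is admissible, subsets of admissible sets are admissible, and so is at least one of any two complementary sets. Let $\cU$ be the family of admissible $(\ell,\lambda\sigma)$-sets that are not negligible. We prove by induction on $|X'|$ that every set
\[
X'=X\cap U_1\cap\dots\cap U_n\qquad(n\ge0,\ U_i\in\cU)
\]
is branched. First observe that
\begin{equation}\label{eq:restrict}
\text{$A\cap X'$ is a $(k-1,\lambda^3\sigma)$-set for every admissible $(k-1,\lambda\sigma)$-set $A$.}
\end{equation}
Indeed, removing $X^c$ from $A$ has the opposite corner $X^c\sm A$. This is not negligible, and its complement contains~$X$. So $A\cap X$ is a $(k-1,\lambda^2\sigma)$-set by the Corner Lemma. When we remove the sets $U_i^c$ from $A\cap X$, the opposite corners contain $X^c\sm U_i$ and their complements contain~$U_i$. A second application of the lemma gives~\eqref{eq:restrict}.

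Taking $A=X$ shows that $X'$ itself is a $(k-1,\lambda^3\sigma)$-set. So we may assume that $X'$ has at least two elements and is not negligible. Call a set \emph{good} if it is admissible or avoids $X'$; subsets of good sets are good. Let $O$ consist of the good $(\ell,\rho)$-sets that do not contain~$X'$. This is an orientation: of two complementary sets, either one avoids $X'$, or neither contains $X'$ and one is admissible. The complement of any $Y\in O$ contains $X'$ or a non-negligible set $X^c\sm Y$. Hence Claim~1 provides a layout for~$O$.

Some edge of this layout displays two good sets. If not, direct every edge towards a side that is not good, and let $t$ be a sink. If $t$ is not a leaf, then $X^c$ meets each of the at most three branches at $t$ in a negligible set, so $X^c$ is meagre. If $t$ is a leaf, then its leaf set $L$ meets $X'$, and $X^c\sm L$ is negligible. In this case $L$ lies in no member of $O$, since it is not good. It is not negligible, since $X^c$ is not meagre. Finally it is not a singleton, since then $L\sub X$ and $X^c$ would be negligible. This contradicts Claim~1.

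Root the layout at the midpoint of such an edge. All the sets $A$ displayed away from the root are good, so the sets $A\cap X'$ are $(k-1,\lambda^3\sigma)$-sets by~\eqref{eq:restrict}. It therefore suffices to show that $L\cap X'$ is branched for every leaf set~$L$. This is clear if $L$ avoids $X'$, is negligible, or is a singleton. Otherwise $L$ is an $(\ell,\lambda\sigma)$-set inside an admissible member of~$O$. Then $L\in\cU$ and $L\cap X'\subsetneq X'$, so the induction hypothesis applies. This proves Claim~2.

\medskip
If there is an $(\ell,\rho)$-set $X$ such that neither $X$ nor $X^c$ is meagre, then both are branched by Claim~2, and hence so is~$\Omega$. Otherwise the meagre $(\ell,\rho)$-sets form an orientation~$O$. As no six members of $P$ cover $\Omega$, the complement of a meagre set is never meagre. So Claim~1 applies to $O$, and by Claim~2 all the leaf sets of the resulting layout are branched. Again $\Omega$ is branched.
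\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dual}]
(i) Extend the branch-decomposition to a layout with leaf sets of size at most one: place each isolated vertex at a new leaf, and every other vertex on a new branch next to the leaf of one of its edges. For every displayed set $X$, the set $\partial X$ then lies in a middle set or among the two ends of an edge. So $\Omega$ is $(r,\emptyset)$-branched.

Suppose that $\tau$ is a tangle of order $k$ at scale~$r$. For a singleton $X$ we have $(V(X),V)\in\tau$, so by~\eqref{T} the set $X^c$ is not $\tau$-small. Hence all singletons are $\tau$-small, as is~$\emptyset$. By~\eqref{S} every $(r,\emptyset)$-branched set is $\tau$-small, which is absurd for~$\Omega$.

(ii) Put $r_\ell=(\lambda^3g)^{k-1-\ell}r$. We show for $\ell=k-1,\dots,0,-1$ that $\Omega$ is $(gr_\ell,O)$-branched for every $(\ell,r_\ell)$-orientation~$O$.

Let $\ell=k-1$. By Lemma~\ref{lem:translate}(ii), either $O$ contains the complement of a singleton, or three of its members cover~$\Omega$. The first case is trivial, and in the second we apply Lemma~\ref{lem:bounded}. To pass from $\ell$ to $\ell-1$, let $P$ be an $(\ell-1,r_{\ell-1})$-orientation. If six of its members cover $\Omega$ we apply Lemma~\ref{lem:bounded}. If not, we apply Lemma~\ref{lem:descent} with $\rho=r_\ell$ and $\sigma=gr_\ell$.

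For $\ell=-1$ the empty family is an orientation. So $\Omega$ is $(c_kr,\emptyset)$-branched for $c_k=g(\lambda^3g)^k$. Forgetting the vertices of $G$ in the corresponding layout leaves the required branch-decomposition.
\end{proof}

\section{The Covering Lemma}\label{sec:cover}

The radii in Section~\ref{sec:corner-appl} grow quickly with $k$; our constant $c_k$ is doubly exponential. For Theorem~\ref{thm:unbreakable} we use a different way of controlling the radius. We find a class of coverable sets that we never have to leave when we restrict to a suitable side of a separation and add new balls.

Giving balls a weight exponential in their radius is an idea of Abrishami et al.~\cite{ACKPPR}. In their argument the total weight may grow with the depth of the recursion. The new point is that a sum of boundedly many powers of two has boundedly many non-zero binary digits, and small increments cannot carry it across the gaps between such numbers.

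\begin{LEM}[Covering Lemma]\label{lem:cover}
Let $k\ge1$ and $r\ge0$. There is a family $\cW\ni\emptyset$ of $(10k,48kr)$-coverable vertex sets, closed under subsets, with the following property. For every $W\in\cW$, every $(k,r)$-separation has a side $A$ such that
\begin{equation}\label{eq:cover}
(W\cap A)\cup U\in\cW\quad\text{for every $(2k+1,4r)$-coverable set $U$.}
\end{equation}
\end{LEM}

A \emph{weighted ball} is a pair $\beta=(c,j)$ with $c\in V$ and an integer $j\ge0$. It covers $\ball(c,4jr)$ and has \emph{weight}~$2^j$. We first show that the balls reaching across a separation can be replaced by few balls of no greater weight.

\begin{LEM}\label{lem:trim}
Let $(A,B)$ be a $(k,r)$-separation and $\cF$ a finite family of weighted balls with centres in~$B$. Then the vertices of $A$ covered by $\cF$ can be covered by at most $2k$ weighted balls whose total weight is at most that of~$\cF$.
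\end{LEM}

\begin{proof}
Let $X$ be a set of at most $k$ vertices whose $r$-balls cover $A\cap B$. For $\beta=(c,j)\in\cF$ and $x\in X$ put $h(\beta,x)=4jr-d(c,x)$. Then $\beta$ covers $\ball(x,h(\beta,x))$. Conversely, let $v\in A$ be covered by~$\beta$. A shortest $c$--$v$ path meets $A\cap B$, and so it passes within distance $r$ of some $x\in X$. For this $x$ we have $d(c,x)+d(x,v)\le d(c,v)+2r$, and hence
\begin{equation}\label{eq:reach}
d(x,v)\le h(\beta,x)+2r .
\end{equation}

We may assume that $\cF\ne\emptyset$. Let $h(x)=\max_{\beta\in\cF}h(\beta,x)$. Form a bipartite graph on $X$ and $\cF$ by joining $x$ to $\beta$ if $h(\beta,x)$ is finite and at least $h(x)-2r$. Let $X_0\sub X$ be maximal such that its neighbourhood $\cF_0$ has at most $2|X_0|$ elements. Then every non-empty $X'\sub X\sm X_0$ has more than $2|X'|$ neighbours outside~$\cF_0$. By Hall's theorem we can assign to the vertices $x\in X\sm X_0$ disjoint pairs of neighbours outside~$\cF_0$.

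If $x$ receives $(c,j)$ and $(c',j')$, where $j\le j'$, let $\beta_x=(c,j+1)$. Its weight is at most that of the pair, and it covers $\ball(x,h(x)+2r)$. Our new family consists of $\cF_0$ and these balls~$\beta_x$. Its size and weight are as required.

Let $v$, $\beta$ and $x$ be as in~\eqref{eq:reach}. If $x\notin X_0$, then $\beta_x$ covers~$v$. If $x\in X_0$ is adjacent to $\beta$, then $\beta\in\cF_0$. In the remaining case $d(x,v)\le h(x)$. So $v$ is covered by a ball attaining the maximum $h(x)$, and that ball lies in~$\cF_0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Put $K=8k+2$ and $q=k+2$. Let $\cW$ consist of the sets that can be covered by at most $K$ weighted balls of total weight less than~$2^{K+q}$. Each of these balls has $j\le K+q-1\le12k$, so the members of $\cW$ are $(10k,48kr)$-coverable.

Let $\cF$ be such a cover of $W\in\cW$. Its total weight is a sum of at most $K$ powers of two, and therefore has at most $K$ non-zero binary digits. Being less than $2^{K+q}$, it is at most
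\[
2^{K+q-1}+\dots+2^{q}=2^{K+q}-2^q .
\]
Orient a given $(k,r)$-separation as $(A,B)$ so that at most $K/2$ members of $\cF$ have their centre in $A\sm B$. Keep these, replace the others as in Lemma~\ref{lem:trim}, and add at most $2k+1$ balls with $j=1$ to cover~$U$. We obtain a cover of $(W\cap A)\cup U$ by at most $K/2+2k+(2k+1)=K$ weighted balls. The total weight has grown by at most $4k+2<2^q$, so it is still less than~$2^{K+q}$.
\end{proof}

\section{Applications of the Covering Lemma}\label{sec:cover-appl}

\subsection{Unbreakable parts}

As in~\cite{CLPPS}, we build the decomposition from the root downwards. Each part is supplied by the following exchange argument.

\begin{LEM}\label{lem:part}
For every set $S$ of $(k,r)$-separations there is a set $Z\sub V$ such that:
\begin{enumerate}
\item every component of $G-Z$ lies in $A\sm B$ for some $(A,B)\in S$;
\item $Z\cap A$ is $(2k,3r)$-coverable for every $(A,B)\in S$.
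\end{enumerate}
\end{LEM}

\begin{proof}
Let $\cZ$ be a smallest family of balls of radius $r$ whose union $Z$ satisfies~(i). There is one, since $V$ satisfies~(i). Given $(A,B)\in S$, let $\cZ_0$ consist of the balls in $\cZ$ that lie in $A\sm B$. Replace them by at most $k$ balls of radius $r$ that cover $A\cap B$, and let $Z'$ be the union of the resulting family. A component of $G-Z'$ lies in $A\sm B$ or in $B\sm A$, and in the latter case it avoids~$Z$. So $Z'$ satisfies~(i), which implies $|\cZ_0|\le k$.

Every other ball of $\cZ$ that meets $A$ also meets $B$, and hence meets $A\cap B$. It therefore lies within distance $3r$ of the centre of one of the balls covering $A\cap B$. This proves~(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unbreakable}]
Take $\cW$ from the Covering Lemma. The nodes of $T$ will be non-empty sets $D\sub V$ whose set $N_G(D)$ of outside neighbours lies in~$\cW$. The root is~$V$.

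Given a node $D$, let $S$ be the set of $(k,r)$-separations $(A,B)$ for which \eqref{eq:cover} holds with $W=N_G(D)$. Take $Z$ from Lemma~\ref{lem:part}, pick any $v\in D$, and put
\[
V_D=N_G(D)\cup(Z\cap D)\cup\{v\}.
\]
Applying~\eqref{eq:cover} with $U=(Z\cap A)\cup\{v\}$ shows that $V_D\cap A\in\cW$ for all $(A,B)\in S$. Since $S$ contains an orientation of every $(k,r)$-separation, the part $V_D$ is as required.

The children of $D$ are the vertex sets $D'$ of the components of $G[D\sm V_D]$. Each of them avoids $Z$, so it lies in $A\sm B$ for some $(A,B)\in S$. Hence $N_G(D')\sub V_D\cap A$ lies in~$\cW$, and we can continue. The recursion ends because $v\notin D'$. By induction on $|D|$, the parts at $D$ and its descendants form a tree-decomposition of $G[D\cup N_G(D)]$. Its adhesion sets are of the form $N_G(D')\in\cW$.
\end{proof}

\subsection{Tangles and parts}

This one decomposition gives approximate versions of both Theorem~\ref{thm:tot} and Theorem~\ref{thm:dual}, without canonicity but with linear bounds.

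\begin{THM}\label{thm:linear}
Every tree-decomposition as in Theorem~\ref{thm:unbreakable} has the following properties.
\begin{enumerate}
\item If one of its parts is not $(30k,48kr)$-coverable, then $G$ has a tangle of order $k+1$ at scale~$r$.
\item It distinguishes any two tangles of order greater than $11k$ at scale $48kr$ that are distinguished by a $(k,r)$-separation.
\end{enumerate}
\end{THM}

\begin{proof}
(i) Given such a part $V_t$, take all $(k,r)$-separations $(A,B)$ for which $V_t\cap A$ is $(10k,48kr)$-coverable. No three of the sets $A$ cover $V_t$, so these separations form a tangle.

(ii) Each of the two tangles directs the edges of~$T$. If the decomposition does not distinguish them, they have a common sink~$t$. Orient a given $(k,r)$-separation as $(A,B)$ so that $V_t\cap A$ is $(10k,48kr)$-coverable. We show that either tangle $\tau$ contains $(A,B)$.

The set $U=(V_t\cap A)\cup(A\cap B)$ is $(11k,48kr)$-coverable. Let $Q_1,\dots,Q_n$ be the vertex sets of the components of $G-U$ inside $A$, and put $F_i=Q_1\cup\dots\cup Q_i$. We claim that $(U\cup F_i,V\sm F_i)\in\tau$ for all $i$, which holds for $i=0$ by~\eqref{T}. As $Q_i$ avoids $V_t$, it lies in $A'\sm B'$ for a separation $(A',B')\in\tau$ induced by an edge at~$t$. The graphs $G[U\cup F_{i-1}]$, $G[A']$ and $G[V\sm F_i]$ cover $G$, so the claim follows by induction from~\eqref{T}. Since $U\cup F_n=A$, it implies that $(B,A)\notin\tau$.
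\end{proof}

\subsection{Balanced separators and quasi-isometries}

\begin{proof}[Proof of Corollary~\ref{cor:balanced}]
Take the tree-decomposition from Theorem~\ref{thm:unbreakable}. In a part $V_t$ choose a maximal subset $Y$ with pairwise distances greater than~$96kr$. It suffices to show that $|Y|\le30k$.

Let $X$ be a $(k,r)$-coverable balanced separator for the indicator function of~$Y$. The components of $G-X$ can be divided into two groups, each containing at most $2|Y|/3$ vertices of~$Y$. Indeed, put them into the first group in order of decreasing weight, until this group has weight at least $|Y|/3$ or no component is left. We obtain a separation $(A,B)$ with separator $X$ in which both sides contain at least $|Y|/3$ vertices of~$Y$. One of $Y\cap A$ and $Y\cap B$ is $(10k,48kr)$-coverable, and so it has at most $10k$ elements.
\end{proof}

Nguyen, Scott and Seymour~\cite{NSS} and, independently, Hickingbotham~\cite{Hick} proved that the first two statements below are equivalent. We can now add the other two.

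\begin{THM}\label{thm:qi}
For a class of connected graphs the following are equivalent.
\begin{enumerate}
\item Its members are quasi-isometric, with uniform constants, to graphs of bounded tree-width.
\item For some $k$ and $r$, every member has a tree-decomposition into $(k,r)$-coverable parts.
\item For some $k$ and $r$, every weighting of every member has a $(k,r)$-coverable balanced separator.
\item For some $k$ and $r$, no member has a tangle of order $k$ at scale~$r$.
\end{enumerate}
\end{THM}

\begin{proof}
Corollary~\ref{cor:balanced} shows that (iii) implies~(ii), and Theorem~\ref{thm:linear}(i) shows that (iv) implies~(ii). Now assume~(ii). For every weighting, some part of any given tree-decomposition is a balanced separator, so (iii) holds. A tangle $\tau$ of order $k+1$ at scale $r$ would direct the edges of the decomposition tree, with a sink~$t$. The induction in the proof of Theorem~\ref{thm:linear}(ii), applied to $U=V_t$ and all the components of $G-U$, would then give $(V,V_t)\in\tau$. This contradicts~\eqref{T}, so (iv) holds.
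\end{proof}

\end{document}
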